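\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\oh}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\ev}{{\mathrm{ev}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}
\title[Higher genus invariants of a Pfaffian Calabi-Yau variety]
{Higher genus invariants of a Pfaffian Calabi-Yau variety:\\
verifying the predictions of Hosono and Konishi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Gromov-Witten invariants of R\o dland's Pfaffian
Calabi-Yau $3$-fold in genus $g\leq5$ and in all degrees, confirming the
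predictions of Hosono and Konishi. In every genus we control the potential
at all singular points of the Picard-Fuchs operator, including the second
point of maximal unipotent monodromy. It follows that the genus $g$
potential is determined by the lower genera and by the invariants of degree
at most $2g-2$.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $M\subset\PP^{20}$ be the variety of skew-symmetric $7\times7$ matrices
of rank at most $4$, and let $M^k$ be a general linear section of dimension
$k$. The $3$-fold $Y=M^3$ is Calabi-Yau, with $h^{1,1}=1$ and $\chi=-98$.
Its hyperplane class $p$ has $p^3=14$ and $c_2p=56$. The mirror family of
R\o dland \cite{R} has the Picard-Fuchs operator (with $D=q\,d/dq$)
\begin{equation}\label{PF}
\begin{split}
&(1-289q-57q^2+q^3)(1-3q)^2D^4\\
&+4q(3q-1)(143+57q-87q^2+3q^3)D^3\\
&+2q(-212-473q+725q^2-435q^3+27q^4)D^2\\
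&+2q(-69-481q+159q^2-171q^3+18q^4)D\\
&+q(-17-202q-8q^2-54q^3+9q^4).
\end{split}
\end{equation}
Tj\o tta \cite{T} proved that it computes the genus $0$ invariants of $Y$.
Hosono and Konishi \cite{HK} then predicted the invariants of genus
$g\leq5$ by solving the equations of \cite{BCOV}. Our aim is to prove
their prediction.

Let $V=H^{\ev}(Y,\CC)$, let $I=q^p(1+O(q))=\sum I_jp^j$ be the $V$-valued
solution of (\ref{PF}), and put $t=I_1/I_0$. Write
$F_g=\sum_dN_{g,d}e^{dt}$ for the Gromov-Witten potentials, with degree $0$
terms $14t^3/6$ and $-56t/24$ when $g=0$ and $1$. Let $n_{g,d}$ be the
Gopakumar-Vafa numbers.

\begin{thm}\label{one}
The potentials $F_1,\dots,F_5$ of $Y$ are those predicted in \cite{HK}.
Namely,
\[F_1=-\tfrac73\log q-\tfrac{73}{12}\log I_0-\tfrac12\log Dt
-\tfrac1{12}\log(1-289q-57q^2+q^3),\]
and $F_2,\dots,F_5$ are the unique series which satisfy i)--iii) of
Theorem~\ref{two} below, have the constant map contributions $N_{g,0}$ as
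constant terms, and satisfy
\begin{equation}\label{init}
n_{5,8}=3n_{3,6},\qquad n_{g,d}=0\ \text{ for all other }\
2\leq g\leq5,\ 1\leq d\leq2g-2.
\end{equation}
\end{thm}

To state the result in arbitrary genus, put $v=1/q$ and
\begin{gather*}
\Phi=qI=X^0+X^1p+(P_1p^2-P_0p^3)/14,\\
\cF_g=(X^0)^{2-2g}F_g(X^1/X^0)-\delta_{g,1}(\chi/24-1)\log X^0.
\end{gather*}
Give $V$ the symplectic form
$\omega(\alpha,\beta)=\int_Y(-1)^{\deg\alpha}\alpha\beta$, degrees being
complex. Tj\o tta's theorem says that $\Phi$ lies on the Lagrangian cone
$P_i=\partial\cF_0/\partial X^i$. Let $\Lambda=\la\Phi,D\Phi\ra$ be the
tangent plane, and let $\Pi=\{\mathsf AX+\mathsf BP=0\}$ be a Lagrangian
plane transverse to it. Define a symmetric $n$-form $\cF^\Pi_{g,n}$ on
$\Lambda$ by summing over stable graphs of genus $g$ with $n$ legs. A graph
has weight $1/|\mathrm{Aut}|$, a vertex of genus $h$ carries the
$X$-derivatives of $\cF_h$, and an edge carries
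$-(\mathsf A+\mathsf B\,\partial^2\cF_0)^{-1}\mathsf B$. If $\Pi$ is
constant, these forms are the derivatives of functions $\cF_g^\Pi$ in the
linear coordinates of $V/\Pi$ \cite{ABK}. Call a vector {\em rational} if
it is a $\CC(v)$-combination of derivatives of $\Phi$, and a plane rational
if such vectors span it.

The exponents of $\Phi$ are $(0,0,0,0)$ at $v=0$, $(0,1,3,4)$ at the
apparent singularity $v=3$, and $(0,1,1,2)$ at the {\em conifold points},
the roots $c$ of $v^3-289v^2-57v+1$ \cite{R,HK}. Continue $\Phi$ to a point
$v_0\in\CC$. Call a constant $\Pi=\la\ell_0,\ell_1\ra$ {\em adapted} to
$v_0$ if $\omega(\ell_0,\Phi)$ is holomorphic and nonzero there and
$t_\Pi=\omega(\ell_1,\Phi)/\omega(\ell_0,\Phi)$ is a local coordinate. For
$v_0=0$ we ask instead that $t_\Pi-\log v$ be holomorphic. Every point has
adapted planes. At a conifold point the monodromy is a transvection, and we
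normalize the vanishing cycle $\delta\in V$ and its period
$\mu=\omega(\delta,\Phi)$ so that $\Phi-(\mu\log\mu)\delta$ is holomorphic.

\begin{thm}\label{two}
For every $g\geq1$ the following hold.
\begin{enumerate}
\item[i)] For rational $\Pi$, the values of $\cF^\Pi_{g,n}$ on rational
vectors lie in $\CC(v)$.
\item[ii)] Let $\Pi$ be adapted to $v_0\neq0$. Then $\cF_g^\Pi$ is
holomorphic at $v_0$, except that at a conifold point one must subtract
\[-\tfrac1{12}\log\mu\quad(g=1),\qquad
\frac{B_{2g}}{2g(2g-2)}\,\mu^{2-2g}\quad(g\geq2).\]
\item[iii)] Let $\Pi$ be adapted to $v_0=0$. Then $D\cF_1^\Pi$, and
$\cF^\Pi_g$ for $g\geq2$, are holomorphic at $v_0$.
\end{enumerate}
For $g\geq2$ these properties determine $F_g$ from $F_0,\dots,F_{g-1}$ and
the $N_{g,d}$ with $d\leq2g-2$.
\end{thm}

Part i) is the Feynman rule of \cite{BCOV}, and it supplies the analytic
continuation used in the other parts. Part ii) is the gap condition of
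\cite{HKQ}. Together they still leave a polynomial of arbitrary degree
undetermined in each genus. It is part iii), with (\ref{init}), that makes
the invariants computable. We do not find the initial values for $g\geq6$,
and we make no use of the Grassmannian $3$-fold associated with $v=0$.

Genus one mirror formulas for projective complete intersections are due to
Zinger and Popa \cite{Z,Po}. The higher genus structure for the quintic was
established by Chang-Guo-Li and Guo-Janda-Ruan \cite{CGL,GJR}, and the gap
for Fermat hypersurfaces by Chang-Guo-You-Zhang \cite{CGYZ}. From
\cite{CGL} we take the idea of placing the Calabi-Yau theory inside a
polynomial one. The argument has three steps.
\begin{enumerate}
\item[a)] The theory of $Y$ is a factor of the theory of the Fano $5$-fold
$Z=\operatorname{Bl}_YM^5$. We show this with the master space used by
Fan-Lee \cite{FL} and, for blow-ups in genus $0$, by Iritani \cite{I}.
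\item[b)] When another factor of $Z$ collides with $Y$, the poles of the
two potentials cancel. At a conifold point the other factor is the theory
of a point. At $v=0$ it resembles the theory of a curve, and tautological
vanishing shows that its potential has no pole.
\item[c)] The values (\ref{init}) follow from Castelnuovo's inequality and
from linkage.
\end{enumerate}
Section~1 contains the general tools, and Section~2 applies them to $Y$.

\section{Gromov-Witten theory}

We use Givental's formalism \cite{G}, in the language of Coates and Iritani
\cite{CI}. Our variable $z$ stands for $-\psi$, and odd cohomology is
included.

\smallskip
\noindent{\bf States.} Let $H$ be a finite dimensional super vector space
with a nondegenerate pairing, over a field containing $\CC$. On
$\cH=H((z))$ put $(f,g)=(f(z),g(-z))$, and let $\omega(f,g)$ be the
coefficient of $z^{-1}$. A {\em polarization} is a Lagrangian complement
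$\cP$ of the lattice $L=H[[z]]$. A {\em frame} is a basis of $L$ whose Gram
matrix is independent of $z$. Its multiples by negative powers of $z$ span
a polarization. A second polarization $\cP'$ is the graph of a map
$\cP\to L$. Through $f\mapsto\omega(f,\cdot)$ this map becomes a symmetric
tensor on $L$, the {\em propagator}.

A {\em state} assigns to each polarization continuous symmetric forms
$\la y_1,\dots,y_n\ra_g$ on $L$, for $2g-2+n>0$. The forms for $\cP'$ must
be the sums over stable graphs with the forms for $\cP$ at the vertices and
the propagator on the edges. A state is a {\em product} along an orthogonal
decomposition of $L$ if its mixed correlators vanish for split
polarizations.

The ancestors of a cohomological field theory (CohFT) define a state, and
Givental's $R$-action is a change of frame. A flat unit gives the
{\em base point} $\x=z1$, with
$\la\x,y_1,\dots,y_n\ra_g=(2-2g-n)\la y_1,\dots,y_n\ra_g$. Let $S$ denote
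the fundamental solution, so that $S^*1$ is the $J$-function. The
descendant correlators at any point of Givental's cone are translated
ancestors. They define a state whose lattice is identified by $S^*$ with
the tangent space, and whose base point is the given point.

Put $\cA(y)=\exp\sum\hbar^{g-1}\la y,\dots,y\ra_g/n!$, up to a scalar. Let
$f\in\cH$ act by $\hat f=\omega(f,\x+y)$ for $f\in\cP$ and by
$\hat f=-\hbar\partial_f$ for $f\in L$. Changes of polarization intertwine
these operators. So invariance of $\cA$, up to a scalar, under a quantized
quadratic Hamiltonian is a property of the state. For a block diagonal
Hamiltonian it passes from a product to its factors. This applies to the
string equation, and to the quantum connection $\nabla=d+z^{-1}d\tau\ast$,
for which the ancestor states are {\em parallel}. In a frame where the
connection matrix is a multiple of $z^{-1}$, being parallel means
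\begin{equation}\label{par}
d\la y_1,\dots,y_n\ra_g=\la\nabla\x,y_1,\dots,y_n\ra_g
+\sum_i\la y_1,\dots,[\nabla y_i]_+,\dots,y_n\ra_g .
\end{equation}

\smallskip
\noindent{\bf Splitting.} Suppose that the Frobenius algebra of a CohFT
with flat unit is a direct sum $H_1\oplus H_2$. By formal block
diagonalization, this decomposition lifts uniquely to a $\nabla$-parallel
orthogonal decomposition of $L$ into {\em blocks}. The recursion for the
projectors divides only by differences of eigenvalues on $H_1$ and $H_2$.
The semisimple case of the next lemma is contained in \cite{Te}. The proof
is suggested by the contractibility of the Ran space \cite{BD}.

\begin{lem}\label{split}
In a frame compatible with the blocks, the CohFT is a direct sum.
\end{lem}

\begin{proof}
Let $\Omega$ be the CohFT in that frame. The tangent spaces of the cone are
the parallel transports of $L$, so they split, and the mixed genus $0$
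correlators vanish. Strata span the homology of $\Mb_{0,n}$, so the mixed
genus $0$ classes vanish too.

Suppose that $\Omega_{g,n}(\gamma_1,\dots,\gamma_n)$, with
$\gamma_1\in H_1$ and $\gamma_2\in H_2$, has a nonzero component $\alpha$ of
degree $m$. Take $g$ minimal, and then $m$ minimal. Let $\alpha_r$ be the
degree $m$ class on $\Mb_{g,n+r}$ obtained by inserting the unit of $H_1$
at $r$ further points. It vanishes on every boundary divisor lying over the
boundary of $\Mb_{g,\{1,2\}}$. Indeed, there either all components have
smaller genus, or a rational component carries both $1$ and $2$.

Let $D_{ij}$ be the sum of the divisors on which $i$ and $j$ lie on a
rational tail, and put $\Xi=\prod_{j>n}(D_{1j}-D_{2j})$. Over $M_{g,2}$
this class comes from the $r$-th fibre power of the universal curve, where
each factor vanishes on the fibres. The Leray filtration is multiplicative,
so $\Xi$ vanishes over $M_{g,2}$ for large $r$. By \cite[8.2.8]{De} it is
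then a sum of Gysin images from the above divisors. Hence $\alpha_r\Xi=0$.

Now forget the last point $j$. We have $\alpha_rD_{2j}=0$, because the tail
is mixed. On a component of $D_{1j}$ the tail must have all its insertions
in $H_1$. The genus $g$ factor is then mixed, so by minimality of $m$ the
tail factor has degree $0$. Only the tail $\{1,j\}$ survives the
push-forward, and it gives $\alpha_{r-1}$. Thus $\alpha_r\Xi$ pushes
forward to $\alpha$, a contradiction.
\end{proof}

\noindent{\bf Localization.} For smooth projective $Y\subset B$, let $W$ be
the blow-up of $B\times\mathbf A^1$ along $Y\times0$. Let $\CC^*$ scale
$\mathbf A^1$, and set the equivariant parameter to $1$. The fixed locus is
$F=Y\sqcup Z$ with $Z=\operatorname{Bl}_YB$. Take the theory of $W$ at a
parameter $\tau$ which vanishes with the Novikov variables.

\begin{lem}\label{loc}
The state of $W$ is the product of the states of $Y$ and $Z$, twisted by
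the inverse Euler classes of their normal bundles and taken at the point
$zS^*1|_F$. A vector $f$ corresponds to the tangent vector $S^*f|_F$. Here
rational functions of $z$ are expanded at $z=0$.
\end{lem}

\begin{proof}
We resum the virtual localization formula \cite{GP} as in \cite{G,CGT}.
Vertices carry the twisted theory of $F$. An edge enters its vertices
through insertions $\gamma/(w-\psi)$, where $w$ is a nonzero scalar plus a
nilpotent class. Summing over unmarked rational trees moves the vertices to
a point of the cone of $F$. Localization of the one-point function shows
that this point is $zS^*1|_F$. Let $S_F$ be the fundamental solution there.

A stable vertex now receives the ancestor insertion
$S_F(w)\gamma/(w-\bar\psi)$. A bivalent rational vertex, the unstable case
included, gives $(S_F(w)\gamma,S_F(w')\gamma')/(w+w')$. Let
$\mathsf E(\bar\psi,\bar\psi')$ be the sum over chains joining stable
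vertices. The two expressions show that chains ending at a marking
$\gamma/(z-\psi)$ give $\mathsf E(\bar\psi,-z)S_F(z)\gamma$. For
$R=SS_F^{-1}$, the two-point function of $W$ therefore yields
\[R^*(z)R(z')=1+(z+z')\mathsf E(-z,-z').\]
So $R$ is regular at $0$ and symplectic, and $\mathsf E$ is the edge term
of its action. A leg contributes
\[\Bigl(\frac1{z-\bar\psi}+\mathsf E(\bar\psi,-z)\Bigr)S_F(z)\gamma
=R^*(-\bar\psi)\frac{S(z)\gamma}{z-\bar\psi}.\]
The last fraction is the corresponding ancestor insertion on $W$. Thus
$R^*$ identifies the two states, and $S_F^*R^*=S^*$.
\end{proof}

\noindent{\bf Calabi-Yau $3$-folds.} Embed $V$ in $H^{\ev}(Y)((z))$ by
$\alpha\mapsto z^{1-\deg\alpha}\alpha$. The pairing on $V$ becomes
$\omega/z$. Give $z^mV$ degree $m$, and $z^mH^3(Y)$ degree $m+\frac12$. At
a point $\x\in V$ of the cone, the even part of the lattice is
\[z^{-1}\CC\x+\Lambda+z\x^\perp+z^2V[[z]].\]
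If $\omega(\ell,\x)=1$, it has the graded complement
\[\cP(\ell,\Pi)=z\CC\ell+\Pi+z^{-1}\ell^\perp+z^{-2}V[z^{-1}].\]
The standard polarization has $\ell\in\CC p^3$ and $\Pi=\la p^2,p^3\ra$.
The correlators of $Y$ vanish unless their total degree is $0$.

\begin{lem}\label{bcov}
Let $\ell\in\Pi$. On $\Lambda$, the correlators of $Y$ for $\cP(\ell,\Pi)$
are the $\cF^\Pi_{g,n}$, except that for $g=1$ the derivatives of
$\log\omega(\ell,\cdot)$ are subtracted.
\end{lem}

\begin{proof}
(Compare \cite{CGL}.) Drop the condition $\ell\in\Pi$, and let a bar denote
restriction to $y\in\Lambda$. We claim that $\hat\ell\bar\cA$ is
independent of $\ell$. Let $\mathsf L$ be the string operator, which
quantizes $\frac12\omega(z^{-1}f,f)$. Vectors of $\cP$ of nonzero degree
act by zero after restriction, so
$\overline{\mathsf L\mathcal B}=\hat\ell\,
\overline{\widehat{z^{-1}\x}\,\mathcal B}$ for any function $\mathcal B$.
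For $e\in\x^\perp$ we have $[\widehat{ze},\mathsf L]=-\hbar\hat e$. Hence
$\mathsf L\cA=0$ gives
\[\hat\ell\;\overline{\widehat{z^{-1}\x}\,\widehat{ze}\,\cA}
=\hbar\,\hat e\bar\cA.\]
Moving $\ell$ in the direction $e$ changes $\cA$ by
$-\hbar^{-1}\widehat{z^{-1}\x}\,\widehat{ze}\,\cA$. This proves the claim.

For the standard polarization, the dilaton and divisor equations show that
$\hat\ell\bar\cA$ is the generating function of the derivatives of the
$\cF_g$. Here the factor $\hat\ell$ turns $\chi/24$ into $\chi/24-1$.
Changing $\Pi$ produces the generating function of the $\cF^\Pi_{g,n}$.
Finally, for $\ell\in\Pi$ the operator $\hat\ell$ is multiplication by
$\omega(\ell,\x+y)$.
\end{proof}

Consider a state with even part $V((z))$, and give $z^m$ times its odd
lattice degree $\geq m+\frac12$. Call it a {\em deformation of $Y$ at $\x$}
if the lowest degree terms of its even lattice and base point are those of
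$Y$ at $\x$, its correlators for $\cP(\ell,\Pi)$ vanish in positive total
degree, and its even correlators of total degree $0$ are those of $Y$. All
the propagators involved have degree $\geq0$, and the odd ones have
positive degree. So the condition does not depend on $\ell$, on $\Pi$, or
on the odd polarization.

\section{The Pfaffian variety}

\noindent{\bf The $5$-fold.} From now on $B=M^5$. It is Fano of index $2$,
and $Y$ is cut out in it by two linear forms $s_1,s_2$. Let
$A=H^{\ev}(B)$, let $\xi$ be the Novikov variable, of degree $2$, and put
$\vartheta=z\xi\partial_\xi+p\ast$. For $f\in A[\xi,z]$ write
$S_B^*f=\sum\xi^dJ_{f,d}$ and
\[\Phi_f=\sum_dv^{-1-d-p/z}\prod_{m=1}^d(p+mz)^2\,J_{f,d}|_Y.\]
By \cite{T} and the quantum Lefschetz theorem for $B\subset M^6$, we have
$z\Phi_1=\Phi$. With $\square=\partial_vv\partial_v$,
\begin{equation}\label{lap}
\Phi_{\xi f}=z^2\square\Phi_f,\qquad
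\Phi_{\vartheta f}=-z\partial_v(v\Phi_f).
\end{equation}
A {\em solution} for $B$ is a $\CC[\xi,z]$-linear map $j$ with
$j(\vartheta f)=z\xi\partial_\xi j(f)$.

\begin{lem}\label{five}
We have $H^{\mathrm{odd}}(B)=H^5(B)$ and $\dim A=8$. Moreover:
\begin{enumerate}
\item[i)] At $\xi=1$ the minimal polynomial of $p\ast$ on $A$ is
$u^2\prod_c(u^2-c)$.
\item[ii)] If $\omega(\ell,\Phi)$ is holomorphic at $v_0\neq0$, or lies in
$\CC\{v\}+\CC\{v\}\log v$, then the same holds for every
$\omega(\ell,\Phi_f)$ at $z=1$.
\item[iii)] The blocks of the eigenvalues $u\neq0$ and $u=0$ have formal
solutions with
\begin{align*}
j_u(1)&=e^{2u\sqrt\xi/z}\xi^{-5/4}(1+O(z/\sqrt\xi)),\\
j_0(1)&=\xi^{-1+\eta}\Bigl(1+\sum_{k\geq1}c_k(\eta)(z^2/\xi)^k\Bigr),
\qquad\eta^2=0.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
The smooth locus of $M$ fibres over $\operatorname{Grass}_4(\CC^7)$. The
fibre is the complement of a smooth quadric in $\PP^5$, which has the
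rational homology of $S^5$. By the Lefschetz theorem for smooth
quasi-projective varieties \cite{GM}, the Betti numbers $b_0,\dots,b_4$ of
$B$ are $1,0,1,0,2$. This gives the first assertion, and shows that $A$ is
a quotient of the rank $10$ ring $A_6$ of $M^6$ in \cite[Lemma~2]{T}.

i) The numbers in \cite[Lemmas~2 and 3]{T} give $u\prod_c(u^3-cq)$ for the
characteristic polynomial of $p\ast$ on $A_6$. Quantum Lefschetz \cite{CG},
applied to the derivatives of the $J$-function, gives at $z=0$, $\xi=1$ a
surjection $A_6[q]/(q-p\ast)\to A$ commuting with $p\ast$. On its source
the characteristic polynomial is $u^4\prod(u^2-c)$. The kernel has
dimension $2$, the three $c$ are conjugate over $\QQ$, and the spectrum on
$A$ is symmetric under $u\mapsto-u$. So the characteristic polynomial on
$A$ is $u^2\prod(u^2-c)$.

If $u\prod(u^2-c)$ annihilated $p\ast$, we would have
$\int_Bp^{\ast7}=289\cdot14$. But Pieri's formula gives
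$\la p^i,p^j\ra^B=\la p^{i+1},p^{j+1}\ra^{M^6}$ for lines, so
\[\textstyle\int_Bp^{\ast7}=2\cdot238+2\cdot980+1568=286\cdot14.\]

ii) Set $z=1$. By i), the differential submodule of $A[\xi^{\pm1}]$
generated by $1$ has rank $8$. The quotient is a torsion coherent module
with a connection, hence zero. So some $\xi^rf$ is a polynomial in
$\xi,\vartheta$ applied to $1$. Now use (\ref{lap}). Both classes of
functions are preserved by $\square$, by $\partial_vv$, and by taking
preimages under $\square$.

iii) For a simple eigenvalue, the leading coefficient is the square root of
the norm of the idempotent, which has degree $-5$. For $u=0$, let $e$ be
the component of $1$ in the block. Then $e,\vartheta e$ is a basis, and
homogeneity gives $\vartheta^2e=z\alpha\,\vartheta e+z^2\beta e$ with
$\alpha,\beta\in\CC[[z^2/\xi]]$. This equation is regular singular at
$\xi=\infty$. The Gram determinant of the basis has leading order
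$\xi^{-4}$, so the two exponents have sum $-2$. The operator for $M^6$ in
\cite[\S2]{T} has top term $343q^5(D+1)$. Its hypergeometric modification
annihilates $1\in A$ and has top term
$343\xi^5(D+1)\prod_{m=1}^5(D+m)$. So both exponents are negative integers,
and both equal $-1$.
\end{proof}

\noindent{\bf The blow-up.} The variety $Z=\operatorname{Bl}_YB$ is a
divisor in $B\times\PP^1$. Let $h$ be the class coming from $\PP^1$, so
that $c_1(Z)=p+h$. Let $a,b$ be the Novikov variables for $p,h$. They have
degree $1$, so the ancestors of $Z$ are polynomials in them. Put $v=b/a$
and $\Theta=\xi/a-\vartheta-z$.

\begin{prop}\label{blow}
Theorem~\ref{two} i) holds. There is a homogeneous linear surjection
$f\mapsto[f]$ from $A[\xi,z,a^{\pm1},b]$ to $H^{\ev}(Z)[z,a^{\pm1},b]$ with
$[1]=1$. After a shift of $\tau$ along the unit, it satisfies
\begin{equation}\label{rel}
za\nabla_a[f]=[\vartheta f],\qquad zb\nabla_b[f]=[\Theta f],\qquad
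[\Theta^2f]=v[\xi f]
\end{equation}
for $f\in A[\xi,z]$. The block $\cH_Y$ on which $\Theta$ is nilpotent at
$z=0$ has even rank $4$. Its state is a deformation of $Y$ at
$\rho\Phi(v)$, where $\rho^2=-a^{-2}$, and the projection to its even part
$V((z))$ is
\begin{equation}\label{iota}
\iota[f]=\rho\exp(-z\square/a)\Phi_f.
\end{equation}
\end{prop}

\begin{proof}
{\em The master space.} Blow up the zero section in the total space of
$\oh_B(1)^{2}\oplus\oh_B$. This toric bundle has coordinates
$y_1,y_2,y_0,\sigma$, with equivariant classes $h$, $h$, $h-p+1$, $p-h$.
It contains $W$ as the locus $\sigma y_i=s_i$, $i=1,2$. Put
\[I_f=\sum_{d,n\geq0}\frac{a^db^n\,J_{f,d}\prod_{1}^d(p+mz)^2}
{\prod_1^n(h+mz)^2\prod_1^{n-d}(h-p+1+mz)\prod_1^{d-n}(p-h+mz)},\]
with the usual convention for negative upper limits. By Brown's theorem
\cite{Br} and quantum Lefschetz \cite{CG}, the point $zI_1$ lies on the
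cone of $W$. (Compactify the fibres to a blow-up of $\PP^3$, and keep the
curves of degree $0$ on the hyperplane at infinity.) Differentiating in the
parameters of $B$ shows that the $I_f$ are tangent there. We have
$I_1=1+\tau/z+\cdots$ with $\tau\in a\CC[[a]](h-p+1)$.

Write $I_f=S^*[f]$. By Nakayama's lemma, these vectors and their
$zb\nabla_b$-derivatives span the even lattice. On $W$ the variables $a,b$
have degrees $0,2$, so they span it over $\CC[[a]][b,z]$. Since $W$ is
proper over $\mathbf A^1$, its ancestors have at most a simple pole in the
equivariant parameter. By homogeneity they lie in $\CC[[a]][b]$.

{\em The factor of $Y$.} On $Y$ we have $h=p-1$, so
\[I_f|_Y=\sum_{d,e\geq0}(ab)^db^e\binom{1/z}{e}
\frac{J_{f,d}\prod_1^d(p+mz)^2}{\prod_1^{d+e}(p-1+mz)^2}.\]
Integrals below denote formal stationary phase expansions. Let
$\gamma=\int e^{w/z}(-w)^{(1-p)/z}dw/w$, expanded at $w=-1$. By integration
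by parts, inserting $w^{-n}$ divides it by $\prod_1^n(p-1+mz)$. Expansion
in $b$ now gives
\begin{equation}\label{osc}
\gamma^2(ab)^{p/z}I_f|_Y=\frac1{ab}\iint e^{(w_1+w_2)/z}(w_1w_2+b)^{1/z}\,
\Phi_f\Bigl(\frac{w_1w_2}{ab}\Bigr)dw_1dw_2.
\end{equation}
The critical point is $w_1=w_2=w$, where $w$ is the root of $w^2+w+b$ near
$-1$. The Hessian determinant is $-(2w+1)/w^2$.

Remove the Gaussian constant and the scalar exponentials from (\ref{osc}).
By the string equation the latter do not affect the state. The right side
becomes
\[\iota_w[f]=\rho_w\mathcal G_w\Phi_f\quad\text{at}\quad
v=\frac{w^2}{ab}=\frac{-w}{a(w+1)},\qquad
\rho_w^2=\frac{-w^2}{a^2b^2(2w+1)}.\]
Here $\mathcal G_w=1+O(z)$ is a series of differential operators in $v$
with coefficients in $\CC(a,w)$. On the left, $\gamma^2$ becomes a class
$\Gamma$ equal to $1$ plus terms of positive degree. Stirling's formula
gives $\Gamma(z)\Gamma(-z)=(1-p)^{-2}$, the inverse Euler class of the
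normal bundle. So $\iota_w$ is an isometry on the even part of the factor
of $Y$ in Lemma~\ref{loc}.

The twisting class on the moduli spaces of maps to $Y$ is $1$ plus terms of
positive degree, and the virtual dimension is the number of markings. The
base point $z\iota_w[1]$ is $\rho_w\Phi$ plus terms of positive degree.
Hence this factor is a deformation of $Y$ at $\rho_w\Phi(v)$.

{\em Rationality.} Let $k=\CC((a))$. At $z=0$ the operator $zb\nabla_b$ has
the single eigenvalue $w$ on the factor of $Y$, and its other eigenvalues
vanish at $a=b=0$. So this factor is a block, and its projector is defined
over $k(w)=k(v)$. Taking lowest degree terms in the pairings of projected
vectors shows that $\omega(D^i\Phi,\Phi_f)\in k(v)$ at $z=1$. Since
$k(v)\cap\CC((q))=\CC(v)$, all $\Phi_f$ are rational. Thus
$\rho_w^{-1}\iota_w$ is defined over $k(v)$ in a rational basis of $V$. For
rational $\ell$ and $\Pi$, the correlators of $Y$ at $\Phi$ therefore lie
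in $k(v)$, hence in $\CC(v)$. Lemma~\ref{bcov} gives Theorem~\ref{two} i).

{\em Conjugation.} All these statements are now identities over
$k(w,\rho_w)$, while the state of $W$ is defined over $k(b)$. They remain
true when $w$ is replaced by the other root $\bar w=-b+O(b^2)$. This gives
a second factor which is a deformation of $Y$. Its eigenvalue is $\bar w$,
so it lies inside the twisted theory of $Z$.

Give $a,b,z$ degree $1$, and pass to terms of lowest total degree in that
theory. This is the limit of infinite equivariant parameter. The twisting
disappears, and so does the product involving $h-p+1$ in $I_f|_Z$. Multiply
the limits of the $I_f|_Z$ by $e^{b/z}$, and use them to define $[f]$ on
$Z$. For $f=1$ we get the $J$-function at a multiple of the unit. Comparing
coefficients gives (\ref{rel}). The classes $f$ and $hf$ span $H^{\ev}(Z)$,
so the graded Nakayama lemma gives surjectivity.

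At $a=0$ only exceptional fibres are counted, and $h\ast$ has eigenvalues
$0$ and $-b$ on $H^{\ev}(Z)$, with multiplicities $8$ and $4$. Hence no
other eigenvalue merges with $\bar w$ in the limit, and the projector and
the state of its block have limits. In (\ref{osc}) the phase tends, up to a
constant, to $w_1+w_2+w_1w_2/b$. So $\mathcal G_{\bar w}$ tends to
$\exp(-zb\,\partial_{w_1}\partial_{w_2})=\exp(-z\square/a)$. Also
$v\to b/a$ and $\rho_{\bar w}^2\to-a^{-2}$. The conditions defining a
deformation of $Y$ pass to the limit.
\end{proof}

\noindent{\bf The other blocks.} Set $a=1$ unless it is displayed. At $z=0$
the operator $\Theta^2-v\xi$ on $A[\xi]$ has determinant
\[\xi^8\prod_u\bigl(\xi-(u+\sqrt v)^2\bigr),\]
where $u$ runs over the eight eigenvalues in Lemma~\ref{five}. Its cokernel
maps onto $H^{\ev}(Z)$, of dimension $12$, and $\cH_Y$ has even rank $4$.
So the map is an isomorphism away from $\xi=0$. The remaining blocks
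$\cH_u$ have
\[\xi=(u+\sqrt v)^2,\qquad\Theta=v+u\sqrt v\]
as eigenvalues. Their even rank is $1$ for $u\neq0$ and $2$ for $u=0$. It
also follows that a formal solution of (\ref{rel}) with the exponent of
$\cH_u$ is a horizontal functional on $\cH_u$. By Lemma~\ref{split}, the
state of $Z$ is the product of the states of its blocks.

The odd cohomology of $Z$ is $H^5(Z)$. On it, $p\ast$ and $h\ast$ are $a$
and $b$ times commuting constant matrices. So its block decomposition is
constant, and we always use a constant frame there. The odd part of a block
of even rank $1$ is zero, because products of odd elements are nilpotent
and the pairing is nondegenerate.

\smallskip
\noindent{\bf Cancellation of poles.} Fix $v_0\in\CC$ and an adapted
$\Pi$. Put $\oh=\CC[[v-v_0]]$, and call elements of
$H^{\ev}(Z)\otimes\oh((z))$ {\em regular}. Besides $\cH_Y$, at most one
block $\cH'$ has $\xi=0$ at $v_0$. It is $\cH_{-\sqrt c}$ for $v_0=c$, it
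is $\cH_0$ for $v_0=0$, and otherwise we put $\cH'=0$. The projector to
$\cH_Y\oplus\cH'$ is regular. Let $K$ be the image of
$H^{\ev}(Z)\otimes\oh[[z]]$ under it.

Put $\ell=\ell_0/\omega(\ell_0,\rho\Phi)$ and $\ell'=\ell_1-t_\Pi\ell_0$.
Their pairings with the $\Phi_f$ are single valued, hence holomorphic by
Lemma~\ref{five} ii). By (\ref{lap}) and (\ref{iota}), $\ell$ and $\ell'$
are regular vectors of $\cH_Y$. The vectors $n_0=z^2\ell$ and $n_1=z\ell'$
are $\omega$-orthogonal to the lattice, so they lie in $K$. At $z=0$ their
pairings with $1$ and $zv\nabla_v1$ form a triangular matrix. Its diagonal
entries are units, because $\omega(\ell,\Phi)$ and $\omega(\ell',D\Phi)$
are. So $n_0,n_1$ span an isotropic direct summand $N$ of $K$.

Projection identifies $K'=N^\perp/N$ with a self-dual $\oh[[z]]$-lattice in
the even part of $\cH'$. As $\Pi$ is constant, $K'$ is stable under
$zv\nabla_v$. A prime will denote components and correlators in $\cH'$.

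\begin{lem}\label{red}
Polarize $\cH'$ by a frame whose even part is a basis of $K'$. Let
$y_1,\dots,y_n\in K$, $n\geq1$. Suppose that $\iota y_i$ has degree
$\geq0$, with degree $0$ part $\bar y_i$. Then, at the point $\rho\Phi$,
\[\cF^\Pi_{g,n}(\bar y_1,\dots,\bar y_n)+\la y_1',\dots,y_n'\ra'_g
\ \in\ \oh.\]
\end{lem}

\begin{proof}
Lift the even frame vectors $\beta_i$ to $N^\perp$. This does not change
their Gram matrix. Complete the lifts and $n_0,n_1$ to a frame of $K$ by
two isotropic vectors dual to $n_0,n_1$. Choose a regular frame on the sum
of the other blocks. For the resulting polarization $\tilde\cP$, the
correlators of $Z$ on regular vectors lie in $\oh$.

Compare $\tilde\cP$ with the split polarization given by $\cP(\ell,\Pi)$,
the $\beta_i$, and the same frame on the other blocks. Both contain
$z^{-j}n_0$ and $z^{-j}n_1$ for $j>0$. So every end of the propagator which
lies in $\cH_Y$ lies in the span of $N$, and has positive degree. Also
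$z^{-j}\beta_i$ differs from an element of $\tilde\cP$ by an element of
that span. So no term of the propagator has both ends in $\cH'$. A graph
with an edge therefore has a vertex in $\cH_Y$ of positive total degree,
and it vanishes. The graphs without edges give the stated sum, by
Lemma~\ref{bcov}. The genus one correction in that lemma is regular.
\end{proof}

The lemma applies to the projections of $\x$ and $v\nabla_v\x$. If $v_0$ is
neither $0$ nor a conifold point, then $\cH'=0$, so $D\cF^\Pi_g$ has no
pole. This proves Theorem~\ref{two} ii) at such points, including $v=3$.

\smallskip
\noindent{\bf The conifold points.} Let $v_0=c$. The holomorphic periods
are those of $\delta^\perp$, so $\delta\in\Pi$, and we take
$\ell_1=\delta$. Write $\Phi=\omega(\ell_0,\Phi)\Psi(t_\Pi)$. The
derivative along the cone with respect to $\omega(\ell_0,\cdot)$, at fixed
$\mu$, is $y=\Psi-t_\Pi\,d\Psi/dt_\Pi$. It is holomorphic with values in
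$\delta^\perp$, hence regular by Lemma~\ref{five} ii). Adding a regular
multiple of $z\ell$ makes it $\omega$-orthogonal to $\iota1$, and then to
the whole lattice. This gives a vector of $K$ with no component in $\cH'$.

By Lemma~\ref{red}, $\partial_y\cF_g^\Pi$ has no pole. Together with
homogeneity this shows that, up to a holomorphic function, $\cF_g^\Pi$ is
$C_g\mu^{2-2g}$ for $g\geq2$ and $C_1\log\mu$ for $g=1$. It remains to find
the constants.

The CohFT on $\cH'$ has rank one. By Teleman's classification \cite{Te},
there is a frame $\beta$ with $(\beta,\beta)=1$ in which it consists of
$\kappa$ classes only. If $\x'=zT(z)\beta$, it is
\[T(0)^{2-2g-n}\exp\sum_js_j\kappa_j,\qquad
\exp\Bigl(-\sum_js_jz^j\Bigr)=T(-z)/T(0).\]
Put $\sigma=\sqrt2(\sqrt v-\sqrt c)$. Then
$\nabla_\sigma\beta=(\sigma/z+r(z))\beta$ for an odd power series $r$. The
state is parallel, and it is an expansion of the Witten-Kontsevich
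function. So the quantization of $r$ preserves that function up to a
scalar. By Mumford's formula, $z^{2k-1}$ acts by inserting a nonzero
multiple of $\operatorname{ch}_{2k-1}$ of the Hodge bundle \cite{FP1,G}.
This class vanishes in genus $<k$, and
$\int_{\Mb_{k,1}}\operatorname{ch}_{2k-1}\psi^{k-1}\neq0$. Hence $r=0$. So
$\beta$ solves a differential equation which is regular in $K'$, and it is
a basis of $K'$.

To find $T$, let $\mathsf b(x)=e^{2\sqrt x/z}x^{-1/4}(1+O(z/\sqrt x))$
solve $(zx\partial_x)^2\mathsf b=x\mathsf b$. Integration by parts shows
that
\[[f]\longmapsto\int e^{-\xi/z}\,\mathsf b(v\xi)\,j_{-\sqrt c}(f)\,d\xi\]
solves (\ref{rel}). For $f=1$ and $\xi=w^2/2$, the integral is a unit times
\[\int e^{(\sigma w-w^2/2)/z}\,w^{-2}(1+O(z/w))\,dw.\]
Its expansion at $w=\sigma$ is $e^{\sigma^2/2z}T$, up to a factor
independent of $\sigma$. Therefore
\[T=\lambda\sigma^{-2}\sum_{k\geq0}(2k+1)!!\,(z/\sigma^2)^k(1+O(\sigma)),
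\qquad\lambda\neq0.\]

These coefficients define the class $\mathbb K$ of Kazarian and Norbury.
They show that its intersection numbers are given by topological recursion
on $x=w^2/2$, $y=w/(w^2+1)$ \cite[\S2]{KN}. This is the Bessel curve, with
$y\,dx$ having residues $\pm\nu=\pm\sqrt{-1}/2$. Its free energy is
$-B_{2g}(2\nu)^{2-2g}/(2g(2g-2))$ by \cite{IKT}. That is,
\[\int_{\Mb_g}\mathbb K=(-1)^g\frac{B_{2g}}{2g(2g-2)}.\]

We apply Lemma~\ref{red} three times. In genus $0$, with three insertions
$\nabla_\sigma\x$, the two polar parts are $(\rho\,d\mu/d\sigma)^2/\sigma$
and $\sigma^3T(0)^2$. Hence $(\rho\mu)^2\sim-\lambda^2\sigma^2$. In genus
$1$ we have
\[\la\nabla_\sigma\x'\ra'_1=-\tfrac1{24}\partial_\sigma\log T(0)
\sim1/(12\sigma),\]
so $C_1=-1/12$. For $g\geq2$, the insertion $\x$ shows that the leading
terms of $C_g(\rho\mu)^{2-2g}$ and
$(\lambda\sigma)^{2-2g}\int_{\Mb_g}\mathbb K$ cancel. Thus
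$C_g=B_{2g}/(2g(2g-2))$, and Theorem~\ref{two} ii) is proved.

\smallskip
\noindent{\bf The second point of maximal unipotent monodromy.} Now let
$v_0=0$, so that $\cH'=\cH_0$. We restore $a$ and put $\epsilon=z\eta$. A
check on monomials $\xi^\nu$ shows that
\[[f]\longmapsto e^{b/z}\exp(z\,\partial_bb\,\partial_b)\,
\bigl(j_0(f)|_{\xi=ab}\bigr)\]
solves (\ref{rel}). Divide by $e^{b/z}(ab)^{\eta}$. The components of $[1]$
and $[\vartheta1]$ generate the even lattice of $\cH'$, and their images
form a basis of $\CC(a,b)[\epsilon][[z]]$. So we obtain a basis
$1,\epsilon$ of that lattice, in which
\begin{equation}\label{curve}
\nabla=d+\frac{db+\epsilon\,d\log(ab)}z,\qquad
\x'=\frac z{ab}\sum_{k,l\geq0}c_{kl}(\eta)
\Bigl(\frac{z^2}{ab}\Bigr)^k\Bigl(\frac zb\Bigr)^l,\quad c_{00}=1.
\end{equation}
The pairing is flat and single valued. So $\epsilon$ is self-adjoint and
the Gram matrix is independent of $a,b$. In the grading of $Z$ the two
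vectors have degrees $2$ and $3$. Hence $(1,1)=(\epsilon,\epsilon)=0$,
$(1,\epsilon)$ is a nonzero constant, and the basis is a frame.

The vector $\epsilon$ spans the even nilradical of the algebra. A product
of two odd elements is therefore a multiple of $\epsilon$. So $\epsilon$
annihilates the odd part, and (\ref{curve}) describes $\nabla$ there too.

\begin{lem}\label{frame}
The frame $1,\epsilon$ is a basis of $K'$.
\end{lem}

\begin{proof}
The vector $\iota[\xi]$ has degree $\geq1$, so $[\xi]$ is orthogonal to $N$
modulo $z$. Also $[\xi]'\equiv1$ modulo $z$. Hence $K'$ contains a vector
$e\equiv1$ modulo $z$. With $\theta=v\partial_v+\eta$, it also contains
$z\theta e\equiv\epsilon$. These two vectors have unit Gram determinant, so
they form a basis. Thus $\theta^2e=\alpha e+\beta\,\theta e$ with
$\alpha,\beta\in\oh((z))$. Since $e\in1+z\CC((v))[\eta][[z]]$, both
$\alpha$ and $\beta$ are divisible by $z$. Now $\theta^2$ acts invertibly
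on $v^n\CC[\eta]$ for $n<0$. Induction on the power of $z$ shows that $e$
has no pole at $v=0$, and the lemma follows.
\end{proof}

Give $z^m$, $\epsilon z^m$ and $z^m\cdot(\text{odd vector})$ the
{\em weights} $m-1$, $m$ and $m-\frac12$, as for a target curve.

\begin{lem}\label{van}
A genus $g$ correlator of $\cH'$ vanishes if its total weight exceeds
$2g-2$.
\end{lem}

\begin{proof}
We prove this for integrals of the CohFT against any monomial in $\psi$ and
$\kappa$ classes, whose degree $k$ is counted in the weight. We use
induction on $\dim\Mb_{g,n}$.

If $k\geq\max(g,1)$, the monomial is a sum of tautological classes pushed
forward from boundary divisors \cite[Proposition~2]{FP2}. Passing to such a
divisor lowers $k$ by $1$, and it inserts a dual pair of total weight $-1$.
It also lowers the sum of the numbers $2g_i-2$ over the components by $2$.
So one factor has excessive weight, and it vanishes by induction. Frame
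vectors have weight $\leq0$, so for $g\geq1$ we always have
$k\geq2g-1\geq g$.

There remains the case $g=k=0$. For $n=3$ use parity and the vanishing of
the products of $\epsilon$ with itself and with odd vectors. For $n\geq4$
one insertion must be $\epsilon$. The correlator without it is zero by
induction. Differentiate that correlator by (\ref{par}). The vector
$a\nabla_a\x'$ is $\epsilon/ab$ plus multiples of $z$ of weight $\geq0$.
The latter contribute zero by the case $k\geq1$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
Parts i) and ii) were proved above. For iii), vary $b$ with $ab$ fixed. In
this direction the connection (\ref{curve}) is trivial, apart from a scalar
term which the string equation removes. So by (\ref{par}), differentiating
a correlator of monomials with respect to $1/b$ inserts
$\partial\x'/\partial(1/b)$. The coefficient of $b^{-l}$ in $\x'$ has
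weight $\geq l$. By Lemma~\ref{van} and descending induction on $m$, a
correlator of monomials of total weight $m$ is a polynomial in $1/b$ of
degree at most $2g-2-m$, with coefficients depending on $ab$.

In $(b\nabla_b-b/z)\x'$ the coefficient of $b^{-l}$ again has weight
$\geq l$. Also $\la\x'/z\ra'_g=0$. Therefore
\[\la b\nabla_b\x'\ra'_g=\sum_{l=0}^{2g-2}f_l(ab)\,b^{-l}.\]
The left side is homogeneous of degree $2g-2$ in $a,b$, like the correlator
$\la h\ra_g$ of the $5$-fold $Z$. So $f_l$ is a multiple of
$(ab)^{g-1+l/2}$. At $a=1$ the $l$-th term is a multiple of $v^{g-1-l/2}$,
and it has no pole at $v=0$.

By Lemmas~\ref{red} and \ref{frame}, $D\cF^\Pi_g$ is holomorphic at $v=0$
for all $g\geq1$. For $g\geq2$ the function $\cF_g^\Pi$ is single valued,
by i) and the monodromy invariance of $\Pi$. So it is holomorphic, which
proves iii).

Finally, take two candidates for $F_g$, $g\geq2$, with the same lower
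genera. The difference of their $\cF_g^\Pi$ does not depend on $\Pi$. By
i)--iii) it is a polynomial in $v$. The difference of the $F_g$ is this
polynomial times $(qI_0)^{2g-2}$, and it is a power series in $q$. So it
equals $I_0^{2g-2}$ times a polynomial in $q$ of degree at most $2g-2$. It
vanishes if the $N_{g,d}$ with $d\leq2g-2$ agree.
\end{proof}

\noindent{\bf Curves of low degree.} By a curve we now mean a
Cohen-Macaulay subscheme of dimension $1$, not necessarily reduced or connected.

\begin{lem}\label{cast}
A curve $C\subset Y$ of degree $d=1,\dots,8$ has arithmetic genus at most
$G(d)=0,0,1,1,2,3,4,5$ respectively. If equality holds for $d=6$ or $8$,
then $C$ is arithmetically Cohen-Macaulay and spans a $\PP^3$ or a $\PP^4$
respectively.
\end{lem}

\begin{proof}
Let $Y'$ be a very general hyperplane section. Since $h^{2,0}(Y')\neq0$,
the Noether-Lefschetz theorem gives Picard number $1$. As $14$ is
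square-free, every curve on $Y'$ has degree divisible by $14$. Let
$(1,h_1,h_2,\dots)$ be the $h$-vector of $\Sigma=C\cap Y'$. Castelnuovo's
inequality reads $p_a(C)\leq\sum_{j\geq1}(j-1)h_j$. Equality forces $C$ to
be arithmetically Cohen-Macaulay with the same $h$-vector.

Suppose $h_1\leq2$. Then $\Sigma$ lies in a plane within the hyperplane. As
$Y$ is cut out by cubics and $Y'$ has no curves of degree $\leq3$, this
plane meets $Y$ in a finite scheme. Restrict to it the Pfaffian resolution
\[\oh(-7)\to\oh(-4)^7\to\oh(-3)^7\to\mathcal I_Y.\]
The restriction is exact off a finite set. Since
$H^1(\oh(-1))=H^2(\oh(-2))=0$ on the plane, the intersection imposes
independent conditions on quadrics. Hence $h_3=0$, $d\leq6$ and
$p_a\leq h_2\leq G(d)$.

Suppose $h_1\geq3$, so that $h_2+h_3+\dots\leq4$. If $j\geq2$ and
$0<h_j\leq j$, Macaulay's theorem gives $h_{j+1}\leq h_j$. In case of
equality, Gotzmann's persistence theorem shows that the forms of degree
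$j+1$ through $\Sigma$ have a base curve of degree $h_j$. This curve would
lie on $Y'$, which is impossible. Hence $h_3\leq1$ and $h_4=0$, and $h_3=1$
requires $h_2\geq2$. So $p_a\leq d-3$, with equality only if $h_1=3$ and
$d\geq7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
{\em Genus one.} Put
\[\mathcal E=\cF_1+\tfrac12\log(X^0DX^1-X^1DX^0)
=F_1+\tfrac{73}{12}\log(qI_0)+\tfrac12\log Dt.\]
Projection along $\Pi$ defines a connection on $\det\Lambda$. Let
$\theta_\Pi$ be its form in the basis $\Phi\wedge D\Phi$. Evaluating the
one-loop graph gives
$d\mathcal E=\cF^\Pi_{1,1}(d\Phi)+\frac12\theta_\Pi$ for every $\Pi$. The
form $\theta_\Pi$ is rational for rational $\Pi$. For adapted $\Pi$ it is
the holomorphic form $d\log(\omega(\ell_0,\Phi)^2Dt_\Pi)$. By
Theorem~\ref{two}, $d\mathcal E$ is rational with only simple poles. They
lie at $q=0$, at $q=\infty$, and at the conifold points, where the residue
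is $-1/12$. The expansion $F_1=-\frac73\log q+O(q)$ now gives the formula.

{\em Initial values.} The Gromov-Witten/stable pairs correspondence
\cite{PT} holds for every projective Calabi-Yau $3$-fold, by Pardon
\cite{Pa}. It states that
\[\log\sum P_{n,d}\,y^nQ^d=\sum_{g,d,k}n_{g,d}\frac{(-1)^{g-1}}k
\bigl((-y)^{k/2}-(-y)^{-k/2}\bigr)^{2g-2}Q^{kd}.\]
A stable pair supported on $C$ has $n\geq1-p_a(C)$, with equality only for
$\oh_Y\to\oh_C$. By Lemma~\ref{cast}, $P_{n,d}=0$ for $d\leq8$ and
$n<1-G(d)$. Every nontrivial partition of such a $d$ has
$\sum(1-G(d_i))>1-G(d)$. Hence $n_{g,d}=0$ for $g>G(d)$, which gives the
vanishing in (\ref{init}). We also get $n_{3,6}=P_{-2,6}$ and
$n_{5,8}=P_{-4,8}$. By \cite{Be}, these are the weighted Euler
characteristics of the Hilbert schemes $\mathcal C_6$ and $\mathcal C_8$ of
curves in $Y$ with $(d,p_a)=(6,3)$ and $(8,5)$.

All hyperplane sections of $Y$ are integral, because surfaces in $Y$ have
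degree divisible by $14$. So every $\PP^4$ meets $Y$ in a Gorenstein curve
of degree $14$ with dualizing sheaf $\oh(2)$. Linkage in this curve
preserves $p_a-d$, so it exchanges the types $(6,3)$ and $(8,5)$. Linkage
of Cohen-Macaulay curves commutes with base change \cite{Kl}. So does taking
the linear span of our curves, since $H^1(\mathcal I_C(1))=0$ in $\PP^6$.
By Lemma~\ref{cast}, $\mathcal C_8$ is therefore the scheme of pairs
consisting of a curve of $\mathcal C_6$ and a $\PP^4$ containing its span.
This is a $\PP^2$-bundle over $\mathcal C_6$, so $n_{5,8}=3n_{3,6}$.

{\em Conclusion.} The constants $N_{g,0}$ are known \cite{FP1}. Thus
Theorem~\ref{two} and (\ref{init}) determine $F_2,F_3,F_4,F_5$ in turn, the
number $n_{3,6}$ being read off from $F_3$. The potentials computed in
\cite{HK} satisfy i)--iii) and have the same constant terms. Their Table~2
satisfies (\ref{init}), so the two sets of potentials coincide.
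\end{proof}

In particular, the following numbers of \cite{HK} are invariants of $Y$:
\begin{center}
\begin{tabular}{ccccc}
$n_{1,3}=196$&$n_{1,4}=99960$&$n_{2,5}=12740$&$n_{3,6}=1225$&
$n_{5,8}=3675$
\end{tabular}
\end{center}

\end{document}
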